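\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmq}[theo]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Tcan}{T_{\mathrm{can}}}
\renewcommand{\labelenumi}{(\theenumi)}

\title{Kneser--Haken finiteness for aspherical manifolds and Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Kneser--Haken finiteness theorem to all dimensions. In a closed aspherical manifold $M$, any sufficiently large family of disjoint, two-sided, $\pi_1$-injective aspherical hypersurfaces contains two which cobound an $h$-cobordism. The bound is linear in the number of triangles of a $2$-complex with fundamental group $\pi_1(M)$ and does not depend on the dimension. More generally, a Poincar\'e duality group of dimension $n$ is accessible over its Poincar\'e duality subgroups of dimension $n-1$, with no smallness or acylindricity assumption.

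As applications, we construct a canonical decomposition of every Poincar\'e duality group along such subgroups, and we bound the order of finite groups acting on a new class of closed aspherical manifolds.
\end{abstract}

\section{Introduction}

A manifold or a group is often studied by cutting it repeatedly along objects of codimension one. This is only useful if the process stops. For $3$-manifolds, the basic statement is the finiteness theorem of Kneser~\cite{Kne29} and Haken~\cite{Hak61}: a compact irreducible $3$-manifold contains a bounded number of disjoint, pairwise nonparallel, closed incompressible surfaces. It gives in particular the existence of the JSJ decomposition (see~\cite{NS97}).

The analogous property of groups is \emph{accessibility}, and it is known for finitely presented groups in three main situations. Dunwoody~\cite{Dun85} bounded the size of reduced splittings over finite subgroups. Bestvina--Feighn~\cite{BF91} did the same for splittings over small subgroups. Sela~\cite{Sel97} and Delzant~\cite{Del99} treated $k$-acylindrical splittings, with a bound depending on $k$. Some hypothesis is needed, since even a surface group has arbitrarily large reduced splittings over finitely generated subgroups (see Remark~\ref{rmq:example}).

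None of these results contains the theorem of Kneser and Haken. The fundamental group of a hypersurface usually contains a nonabelian free group, and the dual splitting need not be acylindrical. Accordingly, the known decompositions of Poincar\'e duality groups, due to Kropholler~\cite{Kro90} and Scott--Swarup~\cite{SS07} (see also~\cite[Section~11.6]{GL17}), are along virtually polycyclic subgroups. The pro-$p$ decomposition of Castellano--Zalesskii~\cite{CZ22} relies on acylindrical accessibility. Individual splittings over arbitrary duality subgroups of codimension one were studied by Kropholler--Roller~\cite{KR88,KR89}, and their realisation by submanifolds by Kar--Niblo~\cite{KN13}. We know of no earlier bound on the number of such splittings which can be performed simultaneously.

In this paper we obtain such a bound in every dimension. An \emph{aspherical hypersurface} of an $n$-manifold $M$ is a closed, connected, aspherical $(n-1)$-manifold, embedded $\pi_1$-injectively in the interior of $M$ with a product neighbourhood. All ambient manifolds are connected.

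\begin{theo}[see Theorem~\ref{thm:manifolds}]\label{thm:IntroManifolds}
Let $M$ be a compact aspherical manifold of dimension $n \geq 2$, whose boundary is empty or admits a PL structure. There exists $h(M)$ such that any family of more than $h(M)$ pairwise disjoint aspherical hypersurfaces of $M$ contains two which cobound an $h$-cobordism.

If $M$ is closed and $\pi_1(M)$ is the fundamental group of a simplicial complex with $t$ triangles, one can take $h(M)=3t$.
\end{theo}

For $n=3$ this recovers Haken's theorem for closed two-sided surfaces in aspherical $3$-manifolds. For $n \geq 6$, the $h$-cobordism is a product as soon as the Whitehead group of the hypersurface vanishes.

Theorem~\ref{thm:IntroManifolds} comes from a statement about groups. We write \emph{$\PD^n$ group} for a Poincar\'e duality group of dimension $n$ over $\FF_2$. Such a group $G$ need not be finitely presented, but it has a finite homological triangle number $t(G)$ (Definition~\ref{def:model}). A \emph{hypersurface tree} for $G$ is a nontrivial minimal $G$-tree whose edge stabilisers are $\PD^{n-1}$ groups.

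\begin{theo}[see Theorem~\ref{thm:accessibility}]\label{thm:IntroGroups}
Let $G$ be a $\PD^n$ group with $n \geq 2$ and let $T$ be a hypersurface tree which is not a line. After erasing the vertices of valence two, $T$ has at most $3t(G)$ orbits of edges.
\end{theo}

An edge stabiliser of a hypersurface tree is called a \emph{hypersurface subgroup}. It is \emph{isolated} if it is not normal in $G$ and fixes a point in every hypersurface tree. This is the algebraic counterpart of the canonical surfaces of Neumann--Swarup~\cite{NS97}. For instance, a nonnormal hypersurface subgroup with Serre's property (FA) is isolated.

\begin{theo}[see Theorem~\ref{thm:canonical}]\label{thm:IntroCanonical}
A $\PD^n$ group $G$ with $n \geq 2$ has at most $3t(G)$ conjugacy classes of isolated subgroups. If there is at least one, they are the edge stabilisers of a hypersurface tree $\Tcan$, which is $\Aut(G)$-invariant and compatible with every hypersurface tree.
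\end{theo}

Our last result concerns symmetries. Let $M$ be a closed aspherical manifold whose fundamental group has trivial centre. By a theorem of Borel, a finite group acting effectively on $M$ embeds in $\Out(\pi_1(M))$. It is not known whether the order of such a group is bounded in terms of $M$. Daura Serrano~\cite{Dau25} obtained a bound for locally homogeneous spaces; see~\cite{Mun24} for the general context. We show that a single suitable hypersurface gives a bound, whatever the rest of the manifold is.

\begin{theo}[see Theorem~\ref{thm:actions}]\label{thm:IntroActions}
Let $M$ be a closed aspherical manifold containing an aspherical hypersurface whose fundamental group $C$ is isolated. Suppose that $C$ has trivial centre and that the finite subgroups of $\Out(C)$ have bounded order. Then the finite groups of homeomorphisms of $M$ have bounded order.
\end{theo}

Here is the idea of the proof of Theorem~\ref{thm:IntroGroups}. As in~\cite{Dun85,BF91}, we map a $2$-complex with a free $G$-action to $T$, and we consider the \emph{tracks} lying over an edge $e$. In general their stabilisers can be much smaller than $G_e$, and this is why accessibility can fail. Duality prevents this in our setting. As observed by Kropholler--Roller~\cite{KR89}, a $\PD^{n-1}$ subgroup coarsely separates $G$ into exactly two sides, whereas its subgroups of infinite index do not separate $G$.

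The second fact provides a track over $e$ whose stabiliser has finite index in $G_e$. The first one shows that this track cannot be pushed across a branch point of $T$. The obstruction to pushing it is located in a triangle, and each triangle accounts for at most three such obstructions. The argument takes place in dimension two, which is why the bound is independent of $n$.

The proof uses duality both for $G$ and for the edge groups. We do not know whether the assumption on $G$ is needed.

\begin{ques}
Let $G$ be a finitely presented group. Is there a bound on the number of edges of a reduced splitting of $G$ whose edge groups are closed surface groups?
\end{ques}

Section~\ref{sec:background} contains background on duality, trees and cuts. In Section~\ref{sec:first}, we describe the commensurability relations between edge groups of a hypersurface tree. Theorem~\ref{thm:IntroGroups} is proved in Section~\ref{sec:accessibility}, and Theorem~\ref{thm:IntroManifolds} in Section~\ref{sec:manifolds}, which also contains a fibering criterion. Sections~\ref{sec:canonical} and~\ref{sec:actions} deal with Theorems~\ref{thm:IntroCanonical} and~\ref{thm:IntroActions} respectively.

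\section{Background}\label{sec:background}

Throughout, $k=\FF_2$. Homology and cohomology have coefficients in $k$ unless stated otherwise.

\subsection{Poincar\'e duality groups}

A group $G$ is a \emph{$\PD^n$ group} if the trivial module $k$ has a finite resolution by finitely generated projective $kG$-modules, and if $H^i(G;kG)$ is equal to $k$ for $i=n$ and vanishes for $i \neq n$. We use the following standard facts (see~\cite{Bie81} and~\cite[Chapter~V]{DD89}).

\begin{itemize}
\item For every $kG$-module $V$, we have $H^i(G;V) \simeq H_{n-i}(G;V)$. There is no orientation character over $\FF_2$.
\item A finite index subgroup of a $\PD^n$ group is a $\PD^n$ group.
\item The fundamental group of a closed aspherical $n$-manifold is a $\PD^n$ group.
\end{itemize}

\begin{lem}\label{lem:tophomology}
Let $C$ be a $\PD^m$ group and let $D \subseteq C$ be a subgroup. Then $H_m(D) \simeq k$ if $D$ has finite index in $C$, and $H_m(D)=0$ otherwise. In particular, every $\PD^m$ subgroup of $C$ has finite index.
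\end{lem}

\begin{proof}
By Shapiro's lemma and duality, $H_m(D) \simeq H_m(C;k[C/D]) \simeq H^0(C;k[C/D])$. An invariant element of $k[C/D]$ is a finitely supported constant function on $C/D$, which gives the first assertion. A $\PD^m$ group $D$ satisfies $H_m(D) \simeq k$, which gives the second one.
\end{proof}

From now on, $G$ is a $\PD^n$ group with $n \geq 2$.

\begin{defi}[Model, triangle number]\label{def:model}
A \emph{model} for $G$ is a connected simplicial $2$-complex $X$ with $H^1(X)=0$, on which $G$ acts freely with finitely many orbits of simplices. The \emph{triangle number} $t(G)$ is the least number of orbits of triangles in a model.
\end{defi}

Models exist because $G$ is of type $\mathrm{FP}_2$ over $k$: attach finitely many orbits of discs to a Cayley graph so as to kill its first homology, and subdivide. If $G=\pi_1(Y)$ for a finite simplicial complex $Y$, then the $2$-skeleton of the universal cover of $Y$ is a model. Since $G$ is not free, we have $t(G) \geq 1$.

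We fix a model $X$ realising $t(G)$. It is locally finite. We write $X^0$ for its vertex set, and we call its $1$-simplices \emph{$1$-cells}, keeping the word \emph{edge} for trees.

\subsection{Trees}

A \emph{$G$-tree} is a simplicial tree $T$, not reduced to a point, with a minimal action of $G$ without inversions. The stabiliser of an edge $e$ is denoted by $G_e$. As $G$ is finitely generated, $T$ has finitely many orbits of edges. It has no vertex of valence one. Therefore each of the two half-trees defined by an edge $e$ contains points of any given orbit arbitrarily far from $e$.

A \emph{branch point} is a vertex of valence at least three, possibly infinite. Suppose that $T$ is not a line. Then every point is within bounded distance of a branch point, so $T$ is a union of finite segments which join two branch points and contain no other one. We call these segments \emph{long edges}. All edges in a long edge $I$ have the same stabiliser, namely the pointwise stabiliser of $I$.

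A tree is a \emph{refinement} of $T$ if $T$ is obtained from it by collapsing some orbits of edges. Two $G$-trees are \emph{compatible} if, after subdivision, they have a common refinement. We need the following two results.

\begin{prop}[{\cite[Proposition~2.2]{GL17}}]\label{prop:GL}
Let $S$ and $T$ be $G$-trees such that every edge stabiliser of $S$ fixes a point of $T$. There exists a $G$-tree $\widehat{S}$ refining $S$ such that:
\begin{enumerate}
\item every edge stabiliser of $\widehat{S}$ fixes an edge of $S$ or an edge of $T$;
\item every edge stabiliser of $T$ contains an edge stabiliser of $\widehat{S}$.
\end{enumerate}
\end{prop}

\begin{theo}[{\cite[Theorem~3.7]{CM87}}]\label{thm:CM}
Consider two minimal isometric actions of $G$ on $\mathbb{R}$-trees, with no fixed point, no fixed end and no invariant line. If they have the same translation length function, then the trees are equivariantly isometric.
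\end{theo}

\subsection{Cuts}

We identify a set of vertices or of $1$-cells of $X$ with a cochain. Thus $A+B$ denotes the symmetric difference. For $A \subseteq X^0$, the coboundary $\delta A$ is the set of $1$-cells with exactly one endpoint in $A$. Given a subgroup $D \subseteq G$, a set of cells is \emph{$D$-finite} if it is contained in finitely many $D$-orbits. Commensurable subgroups have the same finite sets in this sense.

\begin{defi}[Cut]
A \emph{$D$-cut} is a $D$-invariant subset $A \subseteq X^0$ such that $\delta A$ is $D$-finite. It is \emph{trivial} if $A$ or its complement is $D$-finite.
\end{defi}

\begin{lem}\label{lem:cuthomology}
The $k$-vector space of $D$-cuts modulo trivial cuts embeds in $H_{n-1}(D)$.
\end{lem}

\begin{proof}
Let $C_*$ be the chain complex of $X$. The sequence $C_2 \to C_1 \to C_0 \to k \to 0$ is exact, and the $C_i$ are finitely generated free $kG$-modules. The complex $\mathrm{Hom}_{kG}(C_*,k[G/D])$ is the complex of $D$-invariant cochains of $X$ with $D$-finite support. Its first cohomology group is therefore
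\[H^1(G;k[G/D]) \simeq H_{n-1}(G;k[G/D]) \simeq H_{n-1}(D).\]
If $A$ is a $D$-cut, then $\delta A$ is a cocycle of this complex. Its class vanishes if and only if $\delta A=\delta B$ for some $D$-invariant, $D$-finite set $B$. Since $X$ is connected, this means that $B$ is $A$ or its complement.
\end{proof}

Let $T$ be a $G$-tree. Since $G$ acts freely on $X^0$, there exist equivariant maps $f$ from $X^0$ to any given orbit of vertices of $T$. Fix such a map. For an edge $e$, let $A_e \subseteq X^0$ be the preimage of one of the two half-trees defined by $e$. A $1$-cell $xy$ belongs to $\delta A_e$ if and only if the segment $[f(x),f(y)]$ contains $e$.

\begin{lem}\label{lem:edgecut}
The set $A_e$ is a nontrivial $G_e$-cut. In particular, $G_e$ has infinite index in $G$.
\end{lem}

\begin{proof}
There are finitely many $G$-orbits of pairs $(xy,e')$ where $xy$ is a $1$-cell and $e'$ is an edge of $[f(x),f(y)]$. Hence $\delta A_e$ is $G_e$-finite. The image under $f$ of a $G_e$-finite set stays within bounded distance of $e$. This holds neither for $A_e$ nor for its complement.
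\end{proof}

\section{First properties of hypersurface trees}\label{sec:first}

\begin{defi}[Hypersurface tree, hypersurface subgroup]
A \emph{hypersurface tree} is a $G$-tree whose edge stabilisers are $\PD^{n-1}$ groups. A \emph{hypersurface subgroup} is an edge stabiliser of a hypersurface tree.
\end{defi}

The next proposition is a form of the computation of relative ends by Kropholler--Roller~\cite{KR89}. It follows at once from Lemmas~\ref{lem:tophomology} and~\ref{lem:cuthomology}.

\begin{prop}\label{prop:twosides}
Let $C \subseteq G$ be a $\PD^{n-1}$ subgroup and let $D \subseteq C$ be a subgroup.
\begin{enumerate}
\item If $D$ has infinite index in $C$, then every $D$-cut is trivial.
\item If $D$ has finite index in $C$, then the sum of two nontrivial $D$-cuts is trivial. \qed
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:valencetwo}
Let $T$ be a hypersurface tree and let $e \neq e'$ be edges with commensurable stabilisers. Then every vertex in the interior of the convex hull of $e \cup e'$ has valence two.
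\end{lem}

\begin{proof}
Let $D=G_e \cap G_{e'}$. Choose the half-trees so that $A_{e'} \subseteq A_e$, with $e'$ lying in the half-tree chosen for $e$. By Lemma~\ref{lem:edgecut}, both sets are nontrivial $D$-cuts. By Proposition~\ref{prop:twosides}(2), the cut $A_e \setminus A_{e'}$ is trivial. Its complement contains $A_{e'}$, so it is not $D$-finite. Hence $A_e \setminus A_{e'}$ is $D$-finite, and its image under $f$ stays within bounded distance of $e$.

Suppose that an interior vertex of the convex hull had a third edge. The preimage of the half-tree beyond this edge would be contained in $A_e \setminus A_{e'}$. But this half-tree contains points of $f(X^0)$ arbitrarily far from $e$, a contradiction.
\end{proof}

If a hypersurface tree is a line, then all its edge stabilisers are equal to the kernel of the action, and so they are normal. The other trees behave as follows.

\begin{coro}\label{coro:commensurator}
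Let $T$ be a hypersurface tree which is not a line.
\begin{enumerate}
\item Two edges have commensurable stabilisers if and only if they lie in the same long edge.
\item For every edge $e$, the group $G_e$ has index at most two in its commensurator. In particular, it is not commensurable with a normal subgroup of $G$.
\item The group $G$ fixes no end of $T$.
\end{enumerate}
\end{coro}

\begin{proof}
Assertion~(1) follows from Lemma~\ref{lem:valencetwo}. It shows that the commensurator of $G_e$ is the setwise stabiliser of the long edge containing $e$. As $G_e$ has infinite index in $G$, this gives Assertion~(2).

If $G$ fixed an end, the stabilisers of the edges of a ray towards this end would form an ascending chain. They would be commensurable by Lemma~\ref{lem:tophomology}. The ray would then lie in a single long edge, which is impossible.
\end{proof}

\section{Accessibility}\label{sec:accessibility}

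Let $T$ be a hypersurface tree. Subdividing $T$ if necessary, we choose the equivariant map $f$ so that \emph{every vertex of $f(X^0)$ has valence two}.

\subsection{Tracks with large stabiliser}

We use Dunwoody's tracks~\cite{Dun85} in the following combinatorial form. Let $e$ be an edge of $T$. Every triangle of $X$ has either zero or two sides in $\delta A_e$. Consider the equivalence relation on $\delta A_e$ generated by being two sides of a common triangle. A \emph{track over $e$} is an equivalence class.

The group $G_e$ permutes the tracks over $e$, and we denote by $G_\tau \subseteq G_e$ the stabiliser of a track $\tau$. Since $\delta A_e$ is $G_e$-finite, there are finitely many $G_e$-orbits of tracks over $e$, and each track $\tau$ is $G_\tau$-finite.

\begin{prop}\label{prop:essentialtrack}
For every edge $e$, there exists a track $\tau$ over $e$ such that $G_\tau$ has finite index in $G_e$.
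\end{prop}

\begin{proof}
Suppose that $G_\tau$ has infinite index in $G_e$ for every track $\tau$ over $e$.

Fix such a track $\tau$. Every triangle has zero or two sides in $\tau$, so $\tau$ is a cocycle. As $X$ is connected and $H^1(X)=0$, there are exactly two subsets of $X^0$ with coboundary $\tau$, and they are complementary. They are preserved by a subgroup $D$ of index at most two in $G_\tau$, so they are $D$-cuts. By Proposition~\ref{prop:twosides}(1), one of them is $D$-finite, hence $G_\tau$-finite. The other one is not, because $G_\tau$ has infinite index in $G$. Let $B_\tau$ be the $G_\tau$-finite one.

We have $gB_\tau=B_{g\tau}$ for every $g \in G_e$, and $B_\tau$ lies within bounded distance of $\tau$ in $X$. There are finitely many $G_e$-orbits of tracks, so there exists $R$ such that $B_\tau$ lies within distance $R$ of $\tau$ for all $\tau$. The tracks are pairwise disjoint and $X$ is locally finite. Hence each vertex belongs to finitely many of the sets $B_\tau$, and the sum $B=\sum_\tau B_\tau$ over all tracks over $e$ is well-defined. It satisfies
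\[\delta B=\sum_\tau \tau=\delta A_e,\]
so that $B$ is $A_e$ or its complement. But $B$ lies within distance $R$ of the $G_e$-finite set $\delta A_e$, so it is $G_e$-finite. This contradicts Lemma~\ref{lem:edgecut}.
\end{proof}

\subsection{Counting the branch points}

A \emph{flag} of $T$ is a pair $(v,e)$, where $v$ is a branch point and $e$ is an edge incident to $v$. Subdivision does not change the number of orbits of flags.

\begin{theo}\label{thm:accessibility}
Let $G$ be a $\PD^n$ group with $n \geq 2$. Every hypersurface tree $T$ has at most $3t(G)$ orbits of flags. In particular, if $T$ is not a line, it has at most $3t(G)$ orbits of long edges.
\end{theo}

\begin{proof}
Say that a triangle $xyz$ of $X$ \emph{detects} a flag $(v,e)$ if the points $f(x)$, $f(y)$ and $f(z)$ lie in three distinct components of $T \setminus \{v\}$, one of which contains the interior of $e$. The vertex $v$ is then the median of these three points. So a triangle detects at most three flags, and it suffices to prove that every flag is detected.

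Let $(v,e)$ be a flag and let $\tau$ be a track over $e$ given by Proposition~\ref{prop:essentialtrack}. Let $a=xy$ be a $1$-cell of $\tau$. The segment $[f(x),f(y)]$ contains $e$. Its endpoints have valence two, so they are distinct from $v$. Therefore it contains exactly one edge at $v$ other than $e$, which we denote by $\nu(a)$. For $g \in G_\tau$, we have $\nu(ga)=g\nu(a)$.

\medskip

\noindent{\bf Claim.} The map $\nu$ is not constant on $\tau$.

\medskip

Indeed, suppose that $\nu$ is constant, equal to $e'$. Then $G_\tau$ fixes $e'$. The group $G_\tau$ has finite index in $G_e$, so it is a $\PD^{n-1}$ group. By Lemma~\ref{lem:tophomology}, it also has finite index in $G_{e'}$. Thus $G_e$ and $G_{e'}$ are commensurable. By Lemma~\ref{lem:valencetwo}, the vertex $v$ has valence two, which is a contradiction.

\medskip

By the claim and the definition of a track, there exists a triangle $xyz$ whose sides $xy$ and $xz$ belong to $\tau$ and satisfy $\nu(xy) \neq \nu(xz)$. The segments from $f(x)$ to $f(y)$ and from $f(x)$ to $f(z)$ arrive at $v$ along the same edge. This edge is $e$, since otherwise it would be equal to both $\nu(xy)$ and $\nu(xz)$. The two segments then leave $v$ along the distinct edges $\nu(xy)$ and $\nu(xz)$. Hence $xyz$ detects $(v,e)$.

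The last assertion holds because every long edge contains the edge of a flag.
\end{proof}

\begin{rmq}\label{rmq:example}
The hypothesis on the edge groups cannot be weakened to finite generation, even for $n=2$. The following example is modelled on those of~\cite{BF91}. Write the fundamental group of the closed orientable surface of genus two as $G=A \ast_{\langle c \rangle} B$, with $A$ and $B$ free of rank two. By M.~Hall's theorem, there are strictly descending chains $A=A_0 \supset A_1 \supset \ldots$ and $B=B_0 \supset B_1 \supset \ldots$ of finite index subgroups containing $c$. For every $N$, the group $G$ is the fundamental group of a segment of groups with vertex groups $A_i \ast_{\langle c \rangle} B_{N-i}$ for $0 \leq i \leq N$, and edge groups $A_i \ast_{\langle c \rangle} B_{N+1-i}$ for $1 \leq i \leq N$. Each edge group is finitely generated and is properly contained in both adjacent vertex groups.
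\end{rmq}

\section{Aspherical manifolds}\label{sec:manifolds}

Let $M$ be a closed aspherical manifold of dimension $n \geq 2$ and let $G=\pi_1(M)$. Let $S_1,\ldots,S_N$ be pairwise disjoint aspherical hypersurfaces, with $N \geq 1$. A \emph{piece} is a component of the compact manifold obtained by cutting $M$ along the $S_i$.

Let $T$ be the Bass--Serre tree of the associated graph of groups. Its edges are the lifts of the $S_i$ to the universal cover $\widetilde{M}$. A vertex corresponding to a piece $W$ has valence $\sum_S [\pi_1(W):\pi_1(S)]$, where $S$ runs over the components of $\partial W$.

\begin{lem}\label{lem:pieces}
The tree $T$ is a hypersurface tree. If $r$ denotes the number of pieces which are $h$-cobordisms, then $N \leq 3t(G)+r$.
\end{lem}

\begin{proof}
The contractible manifold $\widetilde{M}$ is obtained by gluing universal covers of pieces along contractible hypersurfaces, following the tree $T$. By the Mayer--Vietoris sequence, these universal covers are acyclic over $\ZZ$. Hence every piece is aspherical.

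Suppose that a piece $W$ corresponds to a vertex of valence one. Then $\partial W$ is connected and its inclusion in $W$ is a homotopy equivalence. This contradicts $H_n(W,\partial W) \neq 0$. So $T$ has no vertex of valence one. As $G \backslash T$ is finite, the action is minimal, and $T$ is a hypersurface tree.

Now let $v$ be a vertex of valence two, with piece $W$. If the stabiliser of $v$ fixes both incident edges, then $\partial W$ has two components. Both inclusions are $\pi_1$-isomorphisms between aspherical manifolds, so $W$ is an $h$-cobordism. Otherwise the stabiliser of $v$ exchanges the two edges, and $\partial W$ is connected.

Suppose that $T$ is not a line. A long edge may be flipped about its midpoint, which is then a vertex, and all its other interior vertices correspond to $h$-cobordisms. Whether it is flipped or not, the number of $G$-orbits of its edges exceeds by one the number of $G$-orbits of those interior vertices which correspond to $h$-cobordisms. Hence $N-r$ is the number of orbits of long edges, and Theorem~\ref{thm:accessibility} applies.

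If $T$ is a line, then $G \backslash T$ is a circle or a segment. Then $N=r$ or $N=r+1$, and we conclude because $t(G) \geq 1$.
\end{proof}

To deal with manifolds with boundary, we use the reflection group trick of Davis~\cite[Chapter~11]{Dav08}. It states that a compact aspherical manifold $M$ whose boundary is nonempty and admits a PL structure embeds, as a submanifold of codimension zero, in a closed aspherical manifold $M'$ which retracts onto $M$.

\begin{theo}\label{thm:manifolds}
Let $M$ be a compact aspherical manifold of dimension $n \geq 2$, whose boundary is empty or admits a PL structure. If $M$ is closed, let $h(M)=3t(\pi_1(M))$. Otherwise let $h(M)=3t(\pi_1(M'))+b$, where $b$ is the number of components of $\partial M$.

Among any $N>h(M)$ pairwise disjoint aspherical hypersurfaces of $M$, there are two which cobound an $h$-cobordism in $M$.
\end{theo}

\begin{proof}
Suppose that $M$ is closed. By Lemma~\ref{lem:pieces}, some piece is an $h$-cobordism. Its two boundary components come from distinct hypersurfaces, since $M$ is connected and $N \geq 2$.

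Suppose that $\partial M \neq \varnothing$. Because of the retraction, the hypersurfaces are $\pi_1$-injective in $M'$. By Lemma~\ref{lem:pieces}, more than $b$ pieces of $M'$ are $h$-cobordisms. At most $b$ pieces meet $\partial M$. A piece which does not meet $\partial M$ is connected and has its boundary in $M$, so it is contained in $M$. We conclude as before.
\end{proof}

Theorem~\ref{thm:accessibility} also gives a fibering criterion. For $3$-manifolds, a version with the rank in place of the triangle number is due to DeBlois--Friedl--Vidussi~\cite{DFV14}. Fibering questions for manifolds which cover themselves are studied in~\cite{vL18,QSW24}.

\begin{coro}\label{coro:fibering}
Let $M$ be a closed aspherical manifold of dimension $n \geq 2$, let $S$ be a nonseparating aspherical hypersurface, and let $M_m$ be the $m$-fold cyclic cover dual to $S$. Either $M$ cut along $S$ is an $h$-cobordism, or $t(\pi_1(M_m)) \geq 2m/3$ for every $m$. In particular, the first case occurs if $M_m$ is homotopy equivalent to $M$ for infinitely many $m$.
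\end{coro}

\begin{proof}
If the unique piece is not an $h$-cobordism, then every vertex of the dual tree is a branch point. The group $\pi_1(M_m)$ then acts on this tree with $2m$ orbits of flags.
\end{proof}

\section{The canonical tree}\label{sec:canonical}

We return to an arbitrary $\PD^n$ group $G$ with $n \geq 2$. We first show that a hypersurface tree is determined by its edge groups. In this section, a tree which is not a line carries the metric for which every long edge has length one.

\begin{lem}\label{lem:uniqueness}
Let $T$ and $T'$ be hypersurface trees which are not lines. Suppose that every edge stabiliser of either tree is commensurable with an edge stabiliser of the other one. Then $T$ and $T'$ are equivariantly isometric.
\end{lem}

\begin{proof}
Choose equivariant maps $f$ and $f'$ from $X^0$ to the branch points of $T$ and $T'$. Every long edge $I$ of either tree defines a cut $A_I$, up to taking the complement. The distance between $f(x)$ and $f(y)$ is the number of long edges $I$ of $T$ such that $A_I$ separates $x$ from $y$, and similarly for $f'$.

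By Corollary~\ref{coro:commensurator}(1), commensurability of stabilisers defines an equivariant bijection $I \mapsto I'$ between the long edges of $T$ and those of $T'$. Let $D$ be the intersection of the pointwise stabilisers of $I$ and $I'$. By Proposition~\ref{prop:twosides}(2), the set $A_I+A_{I'}$ or its complement is $D$-finite. Only one of them is, since $D$ has infinite index in $G$. Call it $Z_I$. Then $gZ_I=Z_{gI}$ for every $g \in G$.

The pairs $(x,I)$ with $x \in Z_I$ form finitely many $G$-orbits, and $G$ acts freely on $X^0$. So there exists $K$ such that every vertex belongs to at most $K$ of the sets $Z_I$. If neither $x$ nor $y$ belongs to $Z_I$, then $A_I$ separates $x$ from $y$ if and only if $A_{I'}$ does. Therefore
\[\left| d_T(f(x),f(y))-d_{T'}(f'(x),f'(y)) \right| \leq 2K \quad \text{for all } x,y \in X^0.\]
Take $y=g^m x$, divide by $m$ and let $m$ go to infinity. We find that every $g \in G$ has the same translation length in $T$ and in $T'$. The lemma follows from Corollary~\ref{coro:commensurator}(3) and Theorem~\ref{thm:CM}.
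\end{proof}

\begin{coro}\label{coro:equal}
Two commensurable hypersurface subgroups, one of which is not normal, are equal.
\end{coro}

\begin{proof}
Realise each of them as an edge stabiliser in a hypersurface tree, and collapse all the other orbits of edges. By Corollary~\ref{coro:commensurator}(2), neither tree is a line. By Lemma~\ref{lem:uniqueness}, the two trees are equivariantly isometric. By Corollary~\ref{coro:commensurator}(1), the two groups are then the pointwise stabiliser of the same long edge.
\end{proof}

Recall that a hypersurface subgroup is \emph{isolated} if it is not normal and fixes a point in every hypersurface tree. The set of isolated subgroups is $\Aut(G)$-invariant.

\begin{lem}\label{lem:refinement}
Let $S$ be a hypersurface tree whose edge stabilisers are isolated, and let $T$ be any hypersurface tree. Then $S$ has a refinement $\widehat{S}$ which is a hypersurface tree and such that every edge stabiliser of $T$ is an edge stabiliser of $\widehat{S}$.
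\end{lem}

\begin{proof}
Let $\widehat{S}$ be given by Proposition~\ref{prop:GL} and let $D$ be one of its edge stabilisers. Then $D$ is contained in an edge stabiliser $C$ of $S$ or of $T$. By Lemma~\ref{lem:edgecut}, there exists a nontrivial $D$-cut. By Proposition~\ref{prop:twosides}(1), the group $D$ has finite index in $C$. Hence $\widehat{S}$ is a hypersurface tree. It is not a line, since the edge stabilisers of $S$ are not normal.

Every edge stabiliser of $T$ contains an edge stabiliser of $\widehat{S}$, with finite index by Lemma~\ref{lem:tophomology}. The two groups are equal by Corollary~\ref{coro:equal}.
\end{proof}

\begin{theo}\label{thm:canonical}
Let $G$ be a $\PD^n$ group with $n \geq 2$.
\begin{enumerate}
\item There are at most $3t(G)$ conjugacy classes of isolated subgroups.
\item If there is at least one, there exists a hypersurface tree $\Tcan$ whose edge stabilisers are exactly the isolated subgroups. It is unique up to equivariant isometry, and hence $\Aut(G)$-invariant.
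\item In that case, $\Tcan$ is compatible with every hypersurface tree.
\end{enumerate}
\end{theo}

\begin{proof}
Let $C_1,\ldots,C_r$ be pairwise nonconjugate isolated subgroups. For each $i$, let $S_i$ be a hypersurface tree with one orbit of edges having $C_i$ as an edge stabiliser. Set $T_1=S_1$, and let $T_i$ be the refinement of $S_i$ given by Lemma~\ref{lem:refinement} applied to $S_i$ and $T_{i-1}$. Then $C_1,\ldots,C_r$ are all edge stabilisers of $T_r$. So $T_r$ is not a line and has at least $r$ orbits of long edges. Theorem~\ref{thm:accessibility} gives Assertion~(1).

Now take $r$ maximal, and collapse the edges of $T_r$ whose stabiliser is not isolated. This produces $\Tcan$. Uniqueness follows from Lemma~\ref{lem:uniqueness}, which proves Assertion~(2).

Finally, let $T$ be a hypersurface tree and let $\widehat{S}$ be the refinement of $\Tcan$ given by Lemma~\ref{lem:refinement}. No edge stabiliser of $\widehat{S}$ is normal, so $T$ is not a line. Collapse the edges of $\widehat{S}$ whose stabiliser is not an edge stabiliser of $T$. By Lemma~\ref{lem:uniqueness}, the result is $T$ up to subdivision. This proves Assertion~(3).
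\end{proof}

\section{Finite group actions on aspherical manifolds}\label{sec:actions}

We use the following consequence of Smith theory (see~\cite{Bor60}, and~\cite{Bre60} for the parity of the codimension when $p=2$).

\begin{theo}\label{thm:Smith}
Let $\sigma$ be an orientation-preserving homeomorphism of prime order $p$ of a contractible $n$-manifold without boundary. The fixed set of $\sigma$ is nonempty and acyclic for \v{C}ech cohomology over $\FF_p$. It is a cohomology manifold over $\FF_p$ of dimension at most $n-2$.
\end{theo}

\begin{theo}\label{thm:actions}
Let $M$ be a closed aspherical manifold of dimension $n \geq 2$ and let $G=\pi_1(M)$. Let $S$ be an aspherical hypersurface such that $C=\pi_1(S)$ is isolated in $G$ and has trivial centre. Suppose that every finite subgroup of $\Out(C)$ has order at most $\beta$. Then every finite group $F$ of homeomorphisms of $M$ has order at most $6\beta\, t(G)$.
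\end{theo}

\begin{proof}
Let $E$ be the group of all lifts to $\widetilde{M}$ of elements of $F$. It fits in an exact sequence $1 \to G \to E \to F \to 1$. Thus $F$ permutes the $G$-conjugacy classes of isolated subgroups. By Theorem~\ref{thm:canonical}(1), the stabiliser $F_1$ of the class of $C$ has index at most $3t(G)$ in $F$.

The normaliser $N_E(C)$ maps onto $F_1$ with kernel $N_G(C)$. By Corollary~\ref{coro:commensurator}(2), the group $C$ has index at most two in $N_G(C)$. Hence $Q=N_E(C)/C$ is finite and $|F_1| \leq |Q|$.

Let $Z$ be the centraliser of $C$ in $E$. Since $C$ has trivial centre, $Z$ embeds in $Q$, and its image is the kernel of the natural map $Q \to \Out(C)$. So $Z$ is finite and $|Q| \leq \beta |Z|$. It remains to prove that $|Z| \leq 2$.

Otherwise, $Z$ contains an element $\sigma$ of prime order $p$ which preserves the orientation of $\widetilde{M}$. Let $\Phi$ be its fixed set, and let $C^+ \subseteq C$ be the fundamental group of an orientable cover of $S$ of degree at most two. The group $C^+$ commutes with $\sigma$, so it acts freely and properly on $\Phi$. By Theorem~\ref{thm:Smith}, the set $\Phi$ is acyclic over $\FF_p$. The Cartan--Leray spectral sequence therefore gives
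\[H^{n-1}(C^+;\FF_p) \simeq \check{H}^{n-1}(C^+ \backslash \Phi;\FF_p).\]
The right-hand side vanishes, because $C^+ \backslash \Phi$ is a cohomology manifold of dimension at most $n-2$. The left-hand side does not, because $C^+$ is the fundamental group of a closed orientable aspherical $(n-1)$-manifold. This contradiction completes the proof.
\end{proof}

\begin{coro}\label{coro:examples}
Let $M$ be a closed aspherical manifold containing an aspherical hypersurface $S$ such that $\pi_1(S)$ is not normal in $\pi_1(M)$. Suppose that $S$ is one of the following:
\begin{enumerate}
\item an orientable non-Haken hyperbolic $3$-manifold;
\item a locally symmetric manifold of noncompact type whose fundamental group has property~\textup{(T)}.
\end{enumerate}
Then the finite groups of homeomorphisms of $M$ have bounded order.
\end{coro}

\begin{proof}
In both cases $\pi_1(S)$ has property (FA) and trivial centre, and $\Out(\pi_1(S))$ is finite by Mostow rigidity. By Lemma~\ref{lem:pieces}, the group $\pi_1(S)$ is a hypersurface subgroup. It is therefore isolated, and Theorem~\ref{thm:actions} applies.
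\end{proof}

\begin{rmq}
Corollary~\ref{coro:examples} puts no condition on the complement of $S$. For example, let $W$ be any compact smooth aspherical manifold of dimension $\dim S+1$ with nonempty boundary and nontrivial fundamental group. Apply the reflection group trick to a boundary connected sum of $S \times [0,1]$ and $W$. The resulting closed manifold satisfies the hypotheses of the corollary, and its fundamental group retracts onto $\pi_1(S) \ast \pi_1(W)$. The question of bounding finite group actions on closed aspherical manifolds with centreless fundamental group remains open in general.
\end{rmq}

\end{document}
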